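\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Long Cycles and Sparse Spanning Subgraphs\\ in Tough Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is $t$-tough if breaking it into $c\ge2$ components requires deleting at
least $tc$ vertices. Chv\'atal conjectured in 1973 that all sufficiently tough
graphs are Hamiltonian. However, for fixed $t$, the known lower bounds on the
length of a longest cycle in an $n$-vertex $t$-tough graph are only logarithmic
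in $n$.

We prove that for every $t>2$ there is always a cycle of length $n^{\Omega(1)}$,
and that the exponent tends to $1$ as $t$ grows. We also prove that every
sufficiently tough graph has a spanning $2$-connected subgraph of maximum degree
at most three. This confirms a conjecture of Tk\'a\v{c} and Voss in all cases
except the one that is Chv\'atal's conjecture itself. The polynomial bound uses a
win/win between long cycles and guarded separations, resembling one that Jansen, Pilipczuk, and
Wrochna developed for Turing kernelization.
\end{abstract}

\section{Introduction}

An inspector wants to make a round trip through a network without visiting any
station twice. She has been promised one thing only: the network is hard to
shatter, so that cutting it into many pieces takes far more closed stations than
there are pieces. Some promise of this kind is needed for a trip through all
stations, because removing $s$ stations from a round trip leaves at most $s$
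stretches. Is a strong enough promise also sufficient? If we cannot tell, can we
at least guarantee that her trip is long?

These questions are formalized by the notion of \emph{toughness}. A graph $G$ is
\emph{$t$-tough} if $|S|\ge t\cdot\omega(G-S)$ for every vertex set $S$ with
$\omega(G-S)\ge2$, where $\omega$ counts connected components.
Chv\'atal~\cite{Chvatal} conjectured that for some constant $t$, every $t$-tough
graph on at least three vertices is Hamiltonian. Such a constant would have to be
at least $9/4$~\cite{BBV}. We refer to~\cite{Survey} for a survey.

Two relaxations of the conjecture have been studied. The first asks for a long
cycle instead of a spanning one. Broersma, van den Heuvel, Jung, and
Veldman~\cite{BHJV} showed that for fixed $t>0$, every $3$-connected $t$-tough
graph has a cycle of length $\Omega(\log n)$. They also gave $2$-connected
$1$-tough graphs whose cycles all have length $O(\log n)$. This leaves the order
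of growth open for $t>1$. We are not aware of a superlogarithmic bound, for any
fixed $t$, that assumes toughness alone.

The second relaxation keeps the subgraph spanning but allows larger degrees.
Tough graphs have spanning trees of small degree~\cite{Win}, regular
factors~\cite{EJKS}, and closed walks that visit each vertex once or
twice~\cite{EZ}. Hasanvand~\cite{Hasanvand} obtained spanning subgraphs of
bounded degree that contain several edge-disjoint spanning trees. For vertex
connectivity, call a spanning $2$-connected subgraph of maximum degree at most
$k$ a \emph{$k$-trestle}. Tk\'a\v{c} and Voss~\cite{TV} conjectured that for each
$k\ge2$, all sufficiently tough graphs have a $k$-trestle. The case $k=2$ is
Chv\'atal's conjecture. To our knowledge, no case had been proved for general
graphs.

\subparagraph{Our results}
We first determine that the growth is polynomial, and not logarithmic, as soon as
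the toughness exceeds two.

\begin{theorem}\label{thm:poly}
Let $t>2$ and $\eps=\min(1,t-2)$. Every $t$-tough graph on $n\ge3$ vertices has a
cycle of length at least $\frac14n^{c}$, where $c=1/\log_2(5616/\eps)$.
\end{theorem}

For large toughness, the exponent approaches the value predicted by Chv\'atal's
conjecture.

\begin{theorem}\label{thm:almost}
For every $\gamma\in(0,1)$ there is a $t$ such that every $t$-tough graph on
$n\ge3$ vertices has a cycle of length at least $n^{1-\gamma}$.
\end{theorem}

Our other two results concern spanning subgraphs. The proof of
Theorem~\ref{thm:poly} yields the exact toughness threshold for spanning
$m$-connected subgraphs of bounded degree.

\begin{theorem}\label{thm:conn}
For every integer $m\ge2$ and every $t>m-1$ there is a $\Delta$ such that every
$t$-tough graph on more than $m$ vertices has a spanning $m$-connected subgraph
of maximum degree at most $\Delta$. For $t=m-1$ there is no such $\Delta$.
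\end{theorem}

Finally, we settle the conjecture of Tk\'a\v{c} and Voss for all $k\ge3$.

\begin{theorem}\label{thm:trestle}
There is a $t$ such that every $t$-tough graph on at least three vertices has a
$3$-trestle.
\end{theorem}

We do not prove Chv\'atal's conjecture. The values of $t$ in
Theorems~\ref{thm:almost} and~\ref{thm:trestle} are very large, and we have not
tried to optimize them.

\subparagraph{Techniques}
Jansen, Pilipczuk, and Wrochna~\cite{JPW} obtained Turing kernels for
\textsc{$k$-Path} from the following win/win. A large triconnected part of
bounded degree, or of bounded genus, contains a long path. In the absence of such
a part, the graph decomposes along separators of constant size. When a
\emph{modulator} $M$ has been set aside, the resulting pieces may have many
neighbors in $M$, but their other neighbors form a \emph{guard} of constant size.
Such pieces are then shrunk with the help of an oracle.

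We use a similar win/win as an extremal tool, borrowing this terminology and the
circumference bound applied there. In~\cite{JPW} the parts of bounded
degree are supplied by the structure theorem for excluded topological minors,
which does not apply to tough graphs. We show that no structure theorem is needed
if the modulator may be chosen freely. Every graph has either a spanning
triconnected subgraph of bounded degree, and hence a long cycle, or a modulator
$M$ together with a laminar family of many more than $|M|$ sets that have guards
of size two. The modulator is a level set of a dual solution to a linear program.
We then count the guarded sets instead of shrinking them. Deleting the modulator
and suitable guards creates one component for slightly more than two deleted
vertices, which is impossible when $t>2$.

Passing to a triconnected subgraph of small degree in order to find a long cycle
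is an idea of Feder and Motwani~\cite{FM}, who lose a logarithmic factor in the
degree. Our rounding step is a simple instance of iterative
relaxation~\cite{Jain,LNSS}, which Fukunaga, Nutov, and Ravi~\cite{FNR} developed
for degree-bounded vertex connectivity.

Theorem~\ref{thm:almost} rests on a second win/win, applied to a family of
disjoint cycles. Either a small modulator separates the cycles from each other,
or many disjoint paths run between them. In the second case we can merge cycles
while losing few vertices. The difficulty is that a few merged cycles may block
almost all paths. We discard the blocking cycles and continue, and we show that
the losses form a geometric series.

For Theorem~\ref{thm:trestle} we add a matching to a spanning system of long
paths, in the spirit of Ellingham and Zha~\cite{EZ}, who add edges to a
$2$-factor. The matching is selected by a matroid version of Haxell's
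argument~\cite{Haxell,AB}.

\subparagraph{Organization}
Section~\ref{sec:prelim} collects notation and known results.
Section~\ref{sec:guards} proves the general win/win, and
Section~\ref{sec:tough} derives Theorems~\ref{thm:poly} and~\ref{thm:conn} from
it. Theorem~\ref{thm:almost} is proved in Section~\ref{sec:merge} and
Theorem~\ref{thm:trestle} in Section~\ref{sec:matching}. The proofs of two
auxiliary lemmas are in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Graphs are finite and simple unless we call them multigraphs. For
$X\subseteq V(G)$, we write $N_G(X)$ for the set of vertices outside $X$ with a
neighbor in $X$, and $N_G[X]=X\cup N_G(X)$. Every graph counts as $0$-connected.
A family of nonempty sets is \emph{laminar} if any two members are disjoint or
nested. The \emph{children} of a member are the maximal members properly
contained in it, and a \emph{leaf} is a member without children. In a nonempty
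laminar family, fewer members have two or more children than there are leaves.

A $t$-tough graph satisfies $\omega(G-S)\le\max(1,|S|/t)$ for every $S$. If it is
not complete, then its connectivity and minimum degree are at least $2t$, and its
independent sets have at most $n/(t+1)$ vertices.

We use three published results. The first is the circumference bound that drives
the bounded-degree case of~\cite{JPW}; see~\cite{CGYZ} for an earlier polynomial
bound.

\begin{theorem}[\cite{Shan}]\label{thm:shan}
Every $3$-connected graph on $n$ vertices with maximum degree at most $\Delta$,
where $\Delta\ge425$, has a cycle of length at least
$\frac14n^{1/\log_2(\Delta-1)}+2$.
\end{theorem}

Let $S_1,\dots,S_p$ be disjoint vertex sets. An \emph{$\mathcal S$-path} is a
path with its ends in two different sets $S_i$ and no inner vertex in any of
them. The following is a standard consequence of Mader's min-max theorem.

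\begin{theorem}[\cite{Mader}, cf.~\cite{CGGGLS}]\label{thm:mader}
If the maximum number of vertex-disjoint $\mathcal S$-paths is $k$, then some set
of at most $2k$ vertices meets every $\mathcal S$-path.
\end{theorem}

\begin{theorem}[\cite{EJKS}]\label{thm:factor}
If $r$ is a positive even integer, then every $r$-tough graph on more than $r$
vertices has a spanning $r$-regular subgraph.
\end{theorem}

\section{Guarded sets}\label{sec:guards}

This section makes no use of toughness. It shows that guarded sets are the only
obstruction to highly connected spanning subgraphs of bounded degree.

\subsection{Definitions and the win/win}

\begin{definition}
Let $M\subseteq V(G)$. A nonempty set $X\subseteq V(G)$ is \emph{$z$-guarded
relative to $M$} if there is a set $Z\subseteq V(G)\setminus X$ with
\[
|Z|\le z,\qquad N_G(X)\subseteq Z\cup M,\qquad X\cup Z\ne V(G).
\]
We call $Z$ a \emph{guard} of $X$, and $M$ the \emph{modulator}. The set $X$ may
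intersect $M$.
\end{definition}

\begin{definition}
A graph is \emph{$(z,b)$-robust} if for every vertex set $M$, every laminar
family of sets that are $z$-guarded relative to $M$ has at most $b|M|$ members.
\end{definition}

A $(z,b)$-robust graph is also $(z',b)$-robust for all $z'\le z$. Our goal is the
following.

\begin{theorem}\label{thm:robust}
For every integer $z\ge0$ there is a constant $c_z$ with the following property.
If $b\ge1$, then every $(z,b)$-robust graph on at least $z+2$ vertices has a
spanning $(z+1)$-connected subgraph of maximum degree at most $c_zb$. One can
take $c_2=468$.
\end{theorem}

Together with Theorem~\ref{thm:shan}, this gives a win/win that holds in all
graphs.

\begin{corollary}\label{cor:winwin}
Let $G$ be a graph on $n\ge4$ vertices and let $b\ge1$. Then $G$ has a cycle of
length at least $\frac14n^{1/\log_2(468b)}$, or it has a modulator $M$ and a
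laminar family of more than $b|M|$ sets that are $2$-guarded relative to $M$.
\end{corollary}

We raise the connectivity by one at a time. Throughout
Sections~\ref{sec:frac} and~\ref{sec:round}, fix a $(z,b)$-robust graph $G$, a
spanning $z$-connected subgraph $H$ of maximum degree at most $d$, and a root
vertex $r$.

\subsection{Covering the critical sets fractionally}\label{sec:frac}

Every nonempty set $X$ with $r\notin N_H[X]$ satisfies $|N_H(X)|\ge z$. We call
$X$ \emph{critical} if equality holds. An \emph{arc} is an ordered pair $(u,v)$
with $uv\in E(G)$; it has \emph{tail} $u$ and \emph{head} $v$. It \emph{covers}
$X$ if $v\in X$ and $u\notin N_H[X]$. Let $\chi_X$ be the indicator vector of the
arcs that cover $X$.

\begin{lemma}\label{lem:uncross}
If $X$ and $Y$ are critical and intersect, then $X\cap Y$ and $X\cup Y$ are
critical, and $\chi_{X\cap Y}+\chi_{X\cup Y}\le\chi_X+\chi_Y$.
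\end{lemma}
\begin{proof}
We have $N_H[X\cup Y]=N_H[X]\cup N_H[Y]$ and
$N_H[X\cap Y]\subseteq N_H[X]\cap N_H[Y]$. Hence
$|N_H(X\cap Y)|+|N_H(X\cup Y)|\le2z$. Both terms are at least $z$, so both sets
are critical, and moreover $N_H[X\cap Y]=N_H[X]\cap N_H[Y]$. It follows that an
arc covering $X\cap Y$ or $X\cup Y$ covers at least one of $X$ and $Y$. An arc
covering both $X\cap Y$ and $X\cup Y$ covers both $X$ and $Y$.
\end{proof}

\begin{lemma}\label{lem:frac}
There is a vector $x\ge0$, indexed by the arcs, such that $\chi_X\cdot x\ge1$ for
every critical set $X$ and $\sum_vx(u,v)\le b$ for every vertex $u$.
\end{lemma}
\begin{proof}
Suppose not. By Farkas' lemma there are numbers $w_X\ge0$ for the critical sets
and $y_u\ge0$ for the vertices such that
\[
\sum_Xw_X\chi_X(u,v)\le y_u\quad\text{for every arc }(u,v),
\qquad\text{and}\qquad
\sum_Xw_X>b\sum_uy_u .
\]
Keeping $y$ and $\sum_Xw_X$ fixed, choose $w$ to maximize $\sum_Xw_X|X|^2$. The
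support of $w$ is then laminar. Indeed, if two members $X,Y$ intersected without
being nested, Lemma~\ref{lem:uncross} would let us move weight from them to
$X\cap Y$ and $X\cup Y$, which increases the objective.

For $\theta>0$, put $\LL_\theta=\{X:w_X>\theta\}$ and
$M_\theta=\{u:y_u>\theta\}$. Every arc covering a set $X\in\LL_\theta$ has its
tail in $M_\theta$, so $N_G(X)\subseteq N_H(X)\cup M_\theta$. As
$r\notin N_H[X]$, the set $X$ is $z$-guarded relative to $M_\theta$, with guard
$N_H(X)$. Robustness gives $|\LL_\theta|\le b|M_\theta|$. Integrating over
$\theta$ yields $\sum_Xw_X\le b\sum_uy_u$, a contradiction.
\end{proof}

\subsection{Rounding}\label{sec:round}

\begin{lemma}\label{lem:round}
There is a set $F$ of arcs that covers every critical set, such that each vertex
is incident with at most $4b+2d+5$ arcs of $F$.
\end{lemma}
\begin{proof}
We maintain a set $F$ of chosen arcs, a set $E$ of undecided arcs, and a set $B$
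of vertices that contains the tails of all arcs in $E$. Each $u\in B$ has a
budget $b_u$. The invariant is that the following system in
$x\in\mathbb R^E_{\ge0}$ is feasible:
\[
\chi_X\cdot x\ge1\ \text{ for critical $X$ not covered by $F$},
\qquad
\sum_vx(u,v)\le b_u\ \text{ for $u\in B$}.
\]
Initially $F=\emptyset$, all arcs are undecided, $B=V(G)$, and $b_u=b$. The
invariant holds by Lemma~\ref{lem:frac}. While $E\ne\emptyset$, take an extreme
point $x$ of the system and perform one of the following steps.
\begin{enumerate}
\item If $x(u,v)=0$ for some arc of $E$, delete this arc from $E$.
\item If $x(u,v)\ge\frac14$ for some arc of $E$, move this arc to $F$ and lower
$b_u$ by $\frac14$.
\item If some $u\in B$ is the tail of at most $2d+4$ arcs of $E$, move all of
them to $F$ and remove $u$ from $B$.
\end{enumerate}
Each step preserves the invariant.

\begin{claim}
As long as $E\neq\emptyset$, one of the steps applies.
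\end{claim}
\begin{proof}
Suppose not. Then $0<x<\frac14$ on $E$, and $|B|<|E|/(2d+4)$. Call a critical set
\emph{tight} if it is not covered by $F$ and $\chi_X\cdot x=1$. We restrict all
vectors $\chi_X$ to $E$. If two tight sets $X,Y$ intersect, then
Lemma~\ref{lem:uncross} and the positivity of $x$ show that $X\cap Y$ and
$X\cup Y$ are tight and that $\chi_{X\cap Y}+\chi_{X\cup Y}=\chi_X+\chi_Y$. By
the usual uncrossing argument~\cite{Jain}, the vectors of the tight sets
therefore have a basis indexed by a laminar family $\LL$. Since $x$ is an extreme
point, $|E|\le|\LL|+|B|$.

The leaves of $\LL$ are disjoint, and each contains the heads of more than four
arcs of $E$. So there are fewer than $|E|/4$ leaves, and fewer than $|E|/4$
members with two or more children.

Now let $X\in\LL$ have exactly one child $Y$. We have $\chi_X\ne\chi_Y$,
$\chi_X\cdot x=\chi_Y\cdot x$, and $x>0$. Hence some arc $(u,v)\in E$ covers $Y$
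but not $X$. Then $u\in B$ and $u\in N_H[X]\setminus N_H[Y]$, so $X$ is a minimal
member of $\LL$ that meets $N_H[u]$. For fixed $u$, such minimal members are
disjoint, and there are at most $d+1$ of them. Altogether,
\[
|E|\le|\LL|+|B|\le\tfrac12|E|+(d+2)|B|<|E|,
\]
a contradiction.
\end{proof}

When $E$ becomes empty, the invariant says that $F$ covers all critical sets.
Each vertex is the tail of at most $4b$ arcs chosen in step~2 and of at most
$2d+4$ arcs chosen in step~3.

Finally, shrink $F$ to a minimal cover. Suppose that two arcs $a,a'\in F$ have
the same head $v$. Take critical sets $X$ and $X'$ that are covered only by $a$
and only by $a'$, respectively. Both contain $v$, so $X\cup X'$ is critical and
is covered by some arc of $F$. This arc covers $X$ or $X'$, so it is $a$ or $a'$.
Its head is then $v$ and its tail lies outside $N_H[X]\cup N_H[X']$. Thus it
covers both sets, a contradiction. Hence each vertex is the head of at most one
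arc.
\end{proof}

\subsection{Raising the connectivity}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
We construct spanning $j$-connected subgraphs $H_j$ for $j=0,\dots,z+1$, starting
with the edgeless graph $H_0$. Given $H_j$, apply Lemma~\ref{lem:round}, with $j$
in place of $z$, to each of $j+1$ distinct roots. Obtain $H_{j+1}$ by adding all
the resulting arcs as edges.

Suppose that a set $Z$ of at most $j$ vertices separates $H_{j+1}$. Some root $r$
lies outside $Z$. Let $X$ be a component of $H_{j+1}-Z$ that does not contain
$r$. Then $X$ is critical for $H_j$ and $r$, with $N_{H_j}(X)=Z$. An arc covering
$X$ joins $X$ to a vertex outside $X\cup Z$, which is impossible.

Since $b\ge1$, the maximum degree of $H_j$ is at most $a_jb$, where $a_0=0$ and
$a_{j+1}=a_j+(j+1)(9+2a_j)$. Put $c_z=a_{z+1}$. The first values are $a_1=9$,
$a_2=63$, and $a_3=468$.
\end{proof}

\section{Counting guarded sets in tough graphs}\label{sec:tough}

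Theorems~\ref{thm:poly} and~\ref{thm:conn} follow once we exclude the second
outcome of the win/win. The next lemma does this.

\begin{lemma}\label{lem:tough}
Let $z\ge0$ be an integer, let $t>z$, and put $\eps=\min(1,t-z)$. Every $t$-tough
graph is $(z,(4z+4)/\eps)$-robust.
\end{lemma}
\begin{proof}
Let $\LL$ be a nonempty laminar family of sets that are $z$-guarded relative to
$M$, and let $Z_X$ be a guard of $X\in\LL$. If $M$ were empty, then $Z_X$ would
separate the graph with fewer than $2t$ vertices. So $|M|\ge1$.

A member of $\LL$ that is the union of its children has at least two children.
Hence at least half of the members $X$ contain a vertex $v_X$ that lies in none
of their children. These vertices are distinct. Thus at least $|\LL|/2-|M|$
members have such a vertex $v_X$ outside $M$.

On these members, draw an arc from $X$ to $Y$ whenever $v_Y\in Z_X$. All
out-degrees are at most $z$, so the underlying graph is $2z$-degenerate. It
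therefore has an independent set $\LL'$ of size
\[
q\ge\frac{|\LL|/2-|M|}{2z+1}.
\]
Put $S=M\cup\bigcup_{X\in\LL'}Z_X$. For $X\in\LL'$ we have $v_X\notin S$, and the
component of $v_X$ in $G-S$ is contained in $X$. Given distinct $X,Y\in\LL'$, we
may assume $Y\not\subseteq X$, and then $v_Y\notin X$. So $G-S$ has at least $q$
components.

If $q\ge2$, toughness gives $tq\le|M|+zq$. In either case $q\le|M|/\eps$, and
\[
|\LL|\le2|M|+2(2z+1)|M|/\eps\le(4z+4)|M|/\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For $n=3$ the graph is a triangle. For $n\ge4$, Lemma~\ref{lem:tough} shows that
it is $(2,12/\eps)$-robust. Apply Corollary~\ref{cor:winwin} with $b=12/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
The first statement follows from Lemma~\ref{lem:tough} and
Theorem~\ref{thm:robust} with $z=m-1$.

For the second, take a clique partitioned into sets $Z_1,\dots,Z_q$ of size
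$m-1$. For each $i$, add a vertex $v_i$ adjacent to $Z_i$. Then add a set $M$ of
$m-1$ vertices adjacent to all other vertices. Every separating set $S$ contains
$M$. If $S$ contains exactly $j$ of the sets $Z_i$, then $\omega(G-S)\le j+1$ and
$|S|\ge(m-1)(j+1)$. So the graph is $(m-1)$-tough. In a spanning $m$-connected
subgraph, every $v_i$ has a neighbor in $M$. Some vertex of $M$ therefore has
degree at least $q/(m-1)$, and $q$ is arbitrary.
\end{proof}

\section{Merging cycles}\label{sec:merge}

We now turn to Theorem~\ref{thm:almost}. Fix $\gamma\in(0,1)$, and choose an
integer $K_0\ge16$ so large that
\begin{equation}\label{eq:series}
2\sum_{j\ge0}\Bigl(\frac{K_0}{2}\,(8/5)^{j/6}\Bigr)^{-\gamma}<\frac{\gamma}{32}.
\end{equation}
Put $\ell=1600K_0^6$ and $t=2\ell$. Note that~\eqref{eq:series} implies
$\ell^\gamma\ge2$. Let $G$ be a $t$-tough graph on $n\geq3$ vertices. We may
assume that $G$ is not complete.

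\paragraph{An extremal packing.}
A \emph{packing} is a family $\CC$ of vertex-disjoint cycles, each of length at
least $\ell$. We write $\|\CC\|$ for their total length. The \emph{value} of a
nonempty packing is $\|\CC\|/|\CC|^\gamma$.

\begin{lemma}\label{lem:start}
Some packing has value at least $n^{1-\gamma}$.
\end{lemma}
\begin{proof}
Let $\CC$ be an inclusion-wise maximal packing. The uncovered vertices induce a
graph with no cycle of length at least $\ell$. This graph is
$(\ell-1)$-degenerate, so it has an independent set of size at least
$(n-\|\CC\|)/\ell$. Independent sets of $G$ have at most $n/(2\ell+1)$ vertices,
so $\|\CC\|\ge n/2$. As $|\CC|\le n/\ell$, the value of $\CC$ is at least
$n^{1-\gamma}\ell^\gamma/2$.
\end{proof}

Fix a packing $\CC$ of maximum value, and put $p=|\CC|$ and $W=\|\CC\|$. If
$p=1$, then Lemma~\ref{lem:start} finishes the proof. We assume $p\ge2$ and
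construct a packing of larger value. By maximality, for every $\delta>0$,
\begin{equation}\label{eq:max}
\text{a packing with at most $\delta p$ cycles has total length at most }
\delta^\gamma W.
\end{equation}

\paragraph{Paths between the cycles.}
Toughness excludes a small modulator that separates the cycles of $\CC$. This
gives us many disjoint paths.

\begin{lemma}\label{lem:paths}
There is a set $\PP$ of at least $\ell p/8$ vertex-disjoint paths in $G$ such
that each path has its ends on two different cycles of $\CC$, and each cycle
contains the ends of at most $\ell$ paths.
\end{lemma}
\begin{proof}
For each $C\in\CC$, add a set $S_C$ of $\ell$ new vertices adjacent to all
vertices of $C$. Suppose that a set $M$ of fewer than $\ell p/4$ vertices meets
all $\mathcal S$-paths. Call $C$ \emph{live} if neither $S_C$ nor $V(C)$ is
contained in $M$. Fewer than $p/4$ cycles are not live. So more than $3p/4$
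cycles are live, and in particular at least two.

Choose a vertex outside $M$ on each live cycle. These vertices lie in different
components of $G-M$, since otherwise some $\mathcal S$-path would avoid $M$.
Toughness now gives $|M|\ge3tp/4$, a contradiction.

By Theorem~\ref{thm:mader}, there are at least $\ell p/8$ disjoint
$\mathcal S$-paths. Removing their end vertices gives $\PP$.
\end{proof}

The paths of $\PP$ may run through other cycles, and may do so many times. We
keep $\PP$ fixed while the packing changes. A \emph{link} of a packing $\DD$ is a
subpath of a path in $\PP$ that has its ends on two different cycles of $\DD$ and
no inner vertex on any cycle of $\DD$.

\paragraph{One round of merging.}
The next lemma reduces the number of links by a constant factor. The more links
there are, the fewer vertices it loses.

\begin{lemma}\label{lem:merge}
Let $\DD$ be a packing with at most $p$ cycles and with $e$ links. Let $K\ge16$
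be an integer with $e\ge100K^6p$. Then there are a partition of $\DD$ into groups
and a packing $\DD'$ such that:
\begin{enumerate}
\item[(a)] $\DD'$ consists of the cycles that form singleton groups, together
with at most one cycle for each other group;
\item[(b)] $\|\DD'\|\ge\|\DD\|-2K^{-\gamma}W$;
\item[(c)] $\DD'$ has at most $5e/8$ links.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e_C$ be the number of link ends on $C\in\DD$, so that $\sum_Ce_C=2e$. Each
vertex is an end of at most two links. We partition the vertices of $C$ into
subpaths, called \emph{sections}, as follows. Walk once around $C$, and close the
current section as soon as it has more than $|C|/K^2$ vertices or more than
$e_C/K^2$ link ends. This gives at most $2K^2$ sections. Each has at most
$|C|/K^2$ inner vertices and at most $e_C/K^2+2$ link ends.

We start with singleton groups and unite them step by step. Each group is
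represented by one cycle of $G$, and these cycles are disjoint. Some sections
become \emph{spent}. Every unspent section remains a subpath of the cycle of its
group. A group is \emph{small} if it has fewer than $K$ members, and \emph{large}
otherwise. A link of $\DD$ is \emph{usable} if its ends lie in unspent sections
of two different small groups.

Suppose that at least $8K^6p$ links are usable. Number the links along each path
of $\PP$. Links whose numbers have the same parity are vertex-disjoint, so there
are $4K^6p$ vertex-disjoint usable links. In each small group, select one of its
at most $2K^3$ sections uniformly at random. In expectation, at least $p$ of our
links have both ends in selected sections. Fix an outcome in which this happens.
These links form a loopless multigraph on at most $p$ groups, so the multigraph
has a cycle, possibly of length two.

For each group on this multigraph cycle, its two links end at distinct vertices
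of one unspent section. Delete the edges and inner vertices of the subpath of
that section between these two vertices, and declare the section spent. The
remaining paths and the links together form a single cycle. We unite the groups
and represent them by this cycle. It is disjoint from the cycles of all other
groups, because links are internally disjoint from $\DD$ and from each other.

Repeat this step until fewer than $8K^6p$ links are usable. Let $\DD'$ consist of
the cycles that represent small groups. Property~(a) holds by construction.

A group takes part in a step only while it is small, and it grows in each such
step. So every $C\in\DD$ has at most $K$ spent sections and loses at most $|C|/K$
vertices. In particular, all representing cycles have length at least $\ell$.
By~\eqref{eq:max} we have $\|\DD\|\le W$, so the steps lose at most $W/K$
vertices in total. There are at most $p/K$ large groups, so by~\eqref{eq:max}
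their cycles have total length at most $K^{-\gamma}W$. This proves~(b).

A step that unites $j\ge2$ groups spends $j$ sections and lowers the number of
groups by $j-1$. Hence at most $2p$ sections are spent, and they contain at most
$2e/K+4p$ link ends. The number $e'$ of links of $\DD$ between different small
groups therefore satisfies
\[
e'\le8K^6p+2e/K+4p\le e/4.
\]

For each path of $\PP$, list in order its vertices on cycles of $\DD$, and label
them by their groups. The label changes at most $e$ times in total, and $e'$ of
these changes are between small groups. Now delete the entries of large groups. A
maximal run of deleted entries in the interior of a list accounted for at least
two changes and leaves at most one. A run at the end of a list leaves none. So at
most
\[
e'+(e-e')/2\le5e/8
\]
changes remain. To obtain the lists for $\DD'$, we insert the inner vertices of
the links used in small groups, and then delete the vertices lost from spent
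sections. An inserted link lies between two entries with its own label, and
deletions never create additional changes. The changes in the final lists are
exactly the links of $\DD'$, which proves~(c).
\end{proof}

\paragraph{Completing the proof.}
Start with $\CC$. While the current packing has $e\ge100K_0^6p$ links, apply
Lemma~\ref{lem:merge} with
\[
K=\bigl\lfloor(e/100p)^{1/6}\bigr\rfloor .
\]
By~(c), the process ends, with a packing $\CC^*$. Moreover, the round that comes
$j$ rounds before the last one has $K\ge\frac{K_0}{2}(8/5)^{j/6}$. By~(b)
and~\eqref{eq:series},
\[
\|\CC^*\|>(1-\gamma/32)\,W.
\]

Call a cycle of $\CC$ \emph{touched} if it belongs to a non-singleton group in
some round, and let $T$ be the number of touched cycles. The untouched cycles
belong to $\CC^*$. So every path of $\PP$ with both ends on untouched cycles
contains a link of $\CC^*$, and there are at least $\ell p/8-\ell T$ such paths.
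But $\CC^*$ has fewer than $100K_0^6p=\ell p/16$ links. Hence $T>p/16$.

By~(a), the other cycles of $\CC^*$ descend from disjoint sets of at least two
touched cycles each. Therefore $|\CC^*|\le p-T/2\le\frac{31}{32}p$. Since
$(31/32)^\gamma\le1-\gamma/32$, the value of $\CC^*$ exceeds that of $\CC$. This
contradiction proves Theorem~\ref{thm:almost}.

\section{Adding a matching}\label{sec:matching}

The degree bound of Theorem~\ref{thm:conn} is far from three. To prove
Theorem~\ref{thm:trestle}, we start from a spanning system of long paths and add
few edges to it. We need two auxiliary lemmas, which are proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:pathfactor}
For every $L\ge2$ and all sufficiently large $r$, the vertices of every
$r$-regular graph can be partitioned into paths with at least $L$ vertices each.
\end{lemma}

\begin{lemma}\label{lem:haxell}
Consider a matroid of rank $\rho$ in which every element uses at most $q$
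\emph{resources}. Suppose that for every set $U$ of resources, the elements that
use no resource of $U$ have rank at least $\rho-|U|/(2q)$. Then there is a basis
in which no two elements use a common resource.
\end{lemma}

Put $D=48$, $N=D^2$, and $L=N^2$. Let $r$ be an even integer for which
Lemma~\ref{lem:pathfactor} holds, and put $t=\max(r,192DN^2)$. Let $G$ be
$t$-tough. Again we may assume that $G$ is not complete.

\paragraph{Pieces and segments.}
By Theorem~\ref{thm:factor} and Lemma~\ref{lem:pathfactor}, $V(G)$ can be
partitioned into paths with at least $L$ vertices. Choose such a partition with
as few paths as possible. Then ends of different paths are nonadjacent.

Divide each path into subpaths with between $L$ and $2L$ vertices, called
\emph{pieces}. Divide each piece into $N$ consecutive \emph{segments} with
between $N$ and $2N$ vertices, numbered $1,\dots,N$.

We consider at most $N$ partitions of $V(G)$, called \emph{tests}. Each test
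$\tau$ has a demand $\lambda_\tau$, and each of its parts consists of at least
$\sigma_\tau$ segments.
\begin{itemize}
\item The parts of test $0$ are the pieces. Here $\lambda_0=D+2$ and
$\sigma_0=N$.
\item For $D<i\le N-D$, test $i$ splits every piece in two after its $i$-th
segment. Here $\lambda_i=3$ and $\sigma_i=D$.
\end{itemize}
In all cases $\lambda_\tau\le3D$ and $\lambda_\tau/\sigma_\tau\le3/D$. Let
$G_\tau$ be the connected multigraph obtained from $G$ by identifying each part
of $\tau$ to a single vertex.

\paragraph{Selecting the edges.}
The resources are the vertices of $G$, and the pairs $(s,\tau)$ of a segment and
a test. We take the direct sum of the following matroids.
\begin{itemize}
\item For each test $\tau$, we take $\lambda_\tau$ copies of the graphic matroid
of $G_\tau$. In such a copy, an edge $uv$ uses $u$, $v$, and the pairs $(s,\tau)$
for the segments $s$ that contain $u$ or $v$.
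\item For each end $v$ of a path, we take a matroid of rank one. Its elements,
called \emph{hooks}, are the edges $vu$ with $u$ outside the piece of $v$. Such a
hook uses only $u$.
\end{itemize}
Hooks exist because the minimum degree is at least $2t>2L$. Every element uses at
most four resources.

\begin{lemma}\label{lem:select}
This matroid has a basis in which no two elements use a common resource.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:haxell}, it suffices to show that forbidding a set $U$ of
resources lowers the rank by at most $|U|/8$. Let $U_V$ be the set of vertices in
$U$, and let $U_\tau$ be the set of segments $s$ with $(s,\tau)\in U$.

Fix a test $\tau$, and let $S_\tau$ be the union of $U_V$ and the segments in
$U_\tau$. Then $|S_\tau|\le2N|U|$, and the edges still available for $\tau$ are
those of $G-S_\tau$. At most $|U_\tau|+|U_V|/N$ segments are contained in
$S_\tau$. So at most $(|U_\tau|+|U_V|/N)/\sigma_\tau$ parts are contained in
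$S_\tau$. The available edges join the other parts into at most
$\omega(G-S_\tau)\le1+|S_\tau|/t$ components. The graphic matroids therefore lose
a total rank of at most
\[
\sum_\tau\lambda_\tau\Bigl(\frac{|U_\tau|+|U_V|/N}{\sigma_\tau}
+\frac{2N|U|}{t}\Bigr)
\le\frac{3|U|}{D}+\frac{6DN^2|U|}{t}
\le\frac{|U|}{16}+\frac{|U|}{32}.
\]

Now suppose that $j\geq1$ path ends have no available hook. Choose $j'\ge j/2$ of
them from different paths; they are pairwise nonadjacent. Let $S$ be the union of
$U_V$ and their pieces, without the chosen ends themselves. Each chosen end is
isolated in $G-S$. Hence $|S|\ge tj'$, by toughness if $j'\ge2$ and by the
minimum degree if $j'=1$. Since $|S|\le|U|+2Lj'$, we obtain
$j\le2|U|/(t-2L)\le|U|/32$. The losses add up to at most $|U|/8$.
\end{proof}

Let $H$ be the union of the paths and the edges of this basis. The edges selected
from the graphic matroids are distinct and form a matching. Every vertex is used
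as a resource at most once, and a path end receives its own hook in addition. So
$H$ is spanning and has maximum degree at most three. It has the following
properties.
\begin{enumerate}
\item[(P1)] Every nontrivial cut that splits no part of a test $\tau$ is crossed
by at least $\lambda_\tau$ edges selected for $\tau$.
\item[(P2)] Every segment is incident with at most one edge selected for $\tau$.
\item[(P3)] Each end of a piece has an edge in $H$ that leaves the piece, namely
a hook or an edge of its path.
\end{enumerate}

\paragraph{Checking the cuts.}
Suppose that a nontrivial cut $(A,B)$ is crossed by at most one edge of $H$.
By~(P1) for test $0$, it splits some piece. So the only crossing edge is an edge
$f$ of that piece. Let $i$ be the number of the segment containing the earlier
end of $f$.

Assume first that $D<i\le N-D$. Move the vertices of this segment that come after
$f$ to the other side. The resulting cut is nontrivial and splits no part of test
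$i$. By~(P1), three edges selected for test $i$ cross it. By~(P2), at most one of
them has a moved end. So two edges cross $(A,B)$, a contradiction.

Otherwise, $f$ cuts off an initial or final subpath $Q$ of the piece that lies
within $D$ segments. Move $Q$ to the other side. If the resulting cut is
nontrivial, then $D+2$ edges selected for test $0$ cross it, and at most $D$ of
them have an end in $Q$. Again two edges cross $(A,B)$. If the resulting cut is
trivial, then $V(Q)$ is one side of $(A,B)$, and~(P3) gives a crossing edge other
than $f$.

Thus $H$ is $2$-edge-connected. A cut vertex of a $2$-edge-connected graph has
degree at least four, so $H$ is $2$-connected. This proves
Theorem~\ref{thm:trestle}.

\section{Conclusions}

We have shown that toughness above two forces cycles of polynomial length, that
the exponent tends to one, and that sufficiently tough graphs have $3$-trestles.
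In the setting of~\cite{JPW}, Theorem~\ref{thm:poly} says that no oracle is
needed on $t$-tough graphs with $t>2$: an instance of \textsc{$k$-Path} is either
positive or already has $k^{O_t(1)}$ vertices.

Several questions remain. By~\cite{BHJV} and Theorem~\ref{thm:poly}, the
threshold for cycles of polynomial length lies between $1$ and $2$. Where exactly
is it? Theorem~\ref{thm:conn} shows that spanning triconnected subgraphs of
bounded degree cannot take us below two. At the other end, our merging steps may
lose a fixed fraction of each cycle, which is why $t$ depends on $\gamma$ in
Theorem~\ref{thm:almost}. Does some fixed toughness force a cycle of length
$n^{1-o(1)}$, or of length $\Omega(n)$? Finally, what is the least toughness that
guarantees a $3$-trestle?

\appendix
\section{Omitted proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:pathfactor}}

We partition the vertices at random and use matchings between the classes, as is
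common in work on linear arboricity~\cite{Alon}. The classes are $X_0,\dots,X_L$
and $Y_1,\dots,Y_L$, with weights $x_j=4L+j$ and $y_i=3L+i$. Each vertex
independently chooses a class with probability proportional to its weight. Fix
$\eta>0$ with
\[
\frac{1+\eta}{1-\eta}\Bigl(1-\frac1{5L}\Bigr)<1.
\]
Call a vertex \emph{bad} if its number of neighbors in some class differs from
the expectation by more than an $\eta$ fraction. By the Chernoff bound, this has
probability $e^{-\Omega_L(r)}$. The event is independent of the corresponding
events for all vertices at distance more than two, so it depends on at most $r^2$
others. For large $r$, the Lov\'asz Local Lemma gives a partition without bad
vertices.

Keep and orient the edges of the following kinds:
\[
X_j\to X_{j-1}\ \text{ and }\ X_j\to Y_1\quad(1\le j\le L),\qquad
Y_i\to Y_{i+1}\quad(1\le i<L),\qquad Y_L\to X_L.
\]
Form the bipartite graph with an out-copy and an in-copy of each vertex, in which
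an arc $u\to v$ joins the out-copy of $u$ to the in-copy of $v$.

Let each vertex outside $X_0$ send one unit along its outgoing arcs. A vertex of
$X_j$ spreads $2/x_j$ evenly over its neighbors in $Y_1$, and the rest evenly
over its neighbors in $X_{j-1}$. A vertex of $Y_i$ spreads its unit evenly over
its out-neighbors. Up to a factor of at most $(1+\eta)/(1-\eta)$, the amount
received by a vertex of $X_{j-1}$, $Y_1$, $Y_{i+1}$, or $X_L$ is at most
\[
\frac{x_j-2}{x_{j-1}},\qquad\frac{2L}{y_1},\qquad\frac{y_i}{y_{i+1}},\qquad
\frac{y_L}{x_L},
\]
respectively. Each of these is at most $1-1/(5L)$, so no vertex receives more
than one unit. By Hall's theorem, some matching covers the out-copies of all
vertices outside $X_0$.

Similarly, for $1\le j\le L$, let each vertex of $X_{j-1}$ draw one unit evenly
from its neighbors in $X_j$. Since $x_{j-1}/x_j\le1-1/(5L)$, some matching covers
the in-copies of $X_0\cup\dots\cup X_{L-1}$. By the Mendelsohn--Dulmage
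theorem~\cite{MD}, a single matching covers both sets of copies.

This matching partitions the vertices into directed paths and directed cycles.
Each path ends in $X_0$ and can be traced back through $X_1,\dots,X_L$. Each
cycle passes through $Y_1,\dots,Y_L$ and $X_L$. So all of them have more than $L$
vertices. Deleting one edge from each cycle finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:haxell}}

This is a statement of the type proved by Aharoni and Berger~\cite{AB}. We give a
direct proof by Haxell's alternating-tree method~\cite{Haxell}.

Two elements \emph{conflict} if they use a common resource. Consider the
conflict-free independent sets $I$ of maximum size, and suppose that this size is
less than $\rho$. For a sequence $e_1,\dots,e_j$ of elements, let $B_i$ be the
set of elements of $I$ that conflict with $e_i$, and put
$B_{<i}=B_1\cup\dots\cup B_{i-1}$. The sequence, which may be empty, is
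\emph{admissible} if for all $i\le j$:
\begin{itemize}
\item $e_i$ conflicts with no element of $\{e_1,\dots,e_{i-1}\}\cup B_{<i}$;
\item $e_i$ is not spanned by $I\setminus B_{<i}$;
\item $B_i\ne\emptyset$, unless $i=j$.
\end{itemize}
The sets $B_i$ are then disjoint, so $j\le|I|+1$. Choose $I$ and an admissible
sequence for which $(|B_1|,\dots,|B_j|,\infty)$ is lexicographically smallest.

Suppose first that all $B_i$ are nonempty, and let $B$ be their union. The
elements of $B\cup\{e_1,\dots,e_j\}$ use a set $U$ of at most $2q|B|$ resources.
The elements that avoid $U$ have rank at least $\rho-|B|>|I\setminus B|$. So one
of them is not spanned by $I\setminus B$. Appending it gives an admissible
sequence with a smaller tuple, a contradiction.

Hence $j\geq1$ and $B_j=\emptyset$. By the maximality of $|I|$, the set $I+e_j$
contains a circuit $C$. Since $e_j$ is not spanned by $I\setminus B_{<j}$, this
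circuit meets $B_{<j}$. Let $i$ be the least index such that $C$ meets $B_i$, and
take $f\in C\cap B_i$. The set $I'=I-f+e_j$ is independent and conflict-free. For
$h\le i$, the circuit $C$ avoids $B_{<h}$, so $I'\setminus B_{<h}$ and
$I\setminus B_{<h}$ have the same span. Also, $e_j$ conflicts with none of
$e_1,\dots,e_i$. Thus $e_1,\dots,e_i$ is admissible for $I'$, with conflict sets
$B_1,\dots,B_{i-1},B_i-f$. Its tuple is smaller, which is again a contradiction.
\qed

\end{document}
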